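\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}

\begin{document}

\title{The linearization problem for Weyl algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq 3$ the complex Weyl algebra $A_n$ has a finite group of automorphisms that is not conjugate to a linear one. For $n\geq 4$, a single group of order $20$ has uncountably many actions with pairwise Morita inequivalent fixed rings. We also prove, for all $n$, that a finite group of automorphisms of $A_n$ is determined up to conjugacy by its fixed ring. The proofs use \'etale coverings of the center of the fixed ring modulo a large prime.
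\end{abstract}

\maketitle

\section{Introduction and main results}

The symplectic group $Sp_{2n}(\C)$ acts on the complex Weyl algebra $A_n$ by linear changes of the generators. A basic question in the invariant theory of $A_n$ is whether every finite subgroup $\Gamma\subset\Aut(A_n)$ is conjugate to a subgroup of $Sp_{2n}(\C)$. As in affine geometry, we call this the linearization problem. Alev \cite{A} answered it positively for $n=1$, where $\Aut(A_1)$ is an amalgamated product. To the best of our knowledge it has remained open for every $n>1$.

A companion problem asks how much of $\Gamma$ is remembered by the fixed ring $A_n^\Gamma$. It was solved for $n=1$ by Alev, Hodges and Velez \cite{AHV}. Alev and Polo \cite{AP} showed that $A_n^\Gamma\not\cong A_n$ unless $\Gamma$ is trivial. Tikaradze \cite{T1,T3} studied fixed rings by reducing modulo a large prime, where a finite group action becomes an \'etale covering of an open part of the spectrum of the center. In \cite{T2} he used such coverings to recover the abstract group from its fixed ring, for enveloping algebras and rings of differential operators. Here we use this idea to recover the action itself. We answer the linearization problem in the negative for all $n\geq3$, and we solve the isomorphism problem for the rings $A_n^\Gamma$ for all $n$.

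Non-linearizable actions on affine spaces were found by Schwarz \cite{S} and, for finite groups, by Masuda, Moser-Jauslin and Petrie \cite{MMP}. They come from nontrivial equivariant vector bundles, which are recovered as normal bundles of fixed loci \cite{BH}. This argument does not apply directly to $A_n$, since a conjugating automorphism need not respect any given filtration or commutative subalgebra. Reduction modulo $p$ supplies the missing affine space.

Let us define our groups. Let $n\geq 3$, and view $A_n$ as the ring of polynomial differential operators in the variables $a,b,w_1,\dots,w_{n-3},x$. Put $y=\partial/\partial x$. Fix a primitive fifth root of unity $\zeta$ and put $i=\sqrt{-1}$. For a polynomial $c\in\C[w_1,\dots,w_{n-3}]$ (a constant if $n=3$), set $u=ca$ and $v=cb$. Consider the substitutions that fix all $w_j$ and act by
\begin{equation}\label{action}
\begin{aligned}
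\rho:\quad& a\mapsto\zeta a,\quad b\mapsto\zeta^{-1}b,\quad x\mapsto\zeta^{-1}x,\quad y\mapsto\zeta y,\\
\tau:\quad& a\mapsto b,\quad b\mapsto a,\\
& x\mapsto i\big(-v^3x+(1+uv+u^2v^2)\,y\big),\\
& y\mapsto i\big((1-uv)\,x+u^3y\big).
\end{aligned}
\end{equation}
Up to the factor $i$, the matrix of $\tau$ is the one used by Freudenburg and Moser-Jauslin \cite{FM} for their action of $S_3$ on $\C^4$. By Lemma \ref{extend} below, $\rho$ and $\tau$ extend canonically to automorphisms of $A_n$. They generate a group $\Gamma_c\cong\Z/5\Z\rtimes\Z/4\Z$ of order $20$, which is linear if $c=0$.

All homomorphisms and Morita equivalences in this paper are linear over the ground field. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq3$ and $c\neq0$. Then $\Gamma_c$ is not conjugate in $\Aut(A_n)$ to a subgroup of $Sp_{2n}(\C)$. Moreover, $A_n^{\Gamma_c}$ is not Morita equivalent to $A_n^{\Gamma}$ for any finite subgroup $\Gamma\subset Sp_{2n}(\C)$.
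\end{theorem}

The subgroups of $Sp_{2n}(\C)$ of a given order form finitely many conjugacy classes. In $\Aut(A_n)$ they can have moduli of arbitrarily large dimension.

\begin{theorem}\label{moduli}
Let $n\geq4$ and $c,c'\in\C[w_1]$. The following are equivalent.
\begin{enumerate}
\item $\Gamma_c$ and $\Gamma_{c'}$ are conjugate in $\Aut(A_n)$.
\item $A_n^{\Gamma_c}$ and $A_n^{\Gamma_{c'}}$ are Morita equivalent.
\item $c'(w_1)=\lambda\,c(\mu w_1+\nu)$ for some $\lambda,\mu\in\C^*$ and $\nu\in\C$.
\end{enumerate}
\end{theorem}

For example, the polynomials $w_1(w_1-1)(w_1-t)$, $t\in\C$, give uncountably many Morita classes of fixed rings.

Finally, we turn to arbitrary finite groups and arbitrary $n$.

\begin{theorem}\label{iso}
Let $\Gamma,\Gamma'\subset\Aut(A_n)$ be finite subgroups. Every isomorphism $A_n^\Gamma\to A_n^{\Gamma'}$ extends to an automorphism $\psi$ of $A_n$, and $\psi\Gamma\psi^{-1}=\Gamma'$. Hence $A_n^\Gamma\cong A_n^{\Gamma'}$ if and only if $\Gamma$ and $\Gamma'$ are conjugate. Furthermore, $\Aut(A_n^\Gamma)=N(\Gamma)/\Gamma$, where $N(\Gamma)$ is the normalizer of $\Gamma$ in $\Aut(A_n)$.
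\end{theorem}

\section{Proofs}

We first collect some standard properties of Weyl algebras and their fixed rings. Write $A=A_n$, and let $A_S$ denote the $n$-th Weyl algebra over a commutative ring $S$. Over a field, the total degree in the generators is additive on products, so the only units are scalars.

Let $\kk=\overline{\F}_p$ with $p>2$. The center $Z$ of $A_\kk$ is the polynomial ring in the $p$-th powers of the generators, and $A_\kk$ is an Azumaya algebra which is free over $Z$ \cite{R}. The center of $A_{\F_p}$ has the Poisson bracket $\frac1p[\tilde z_1,\tilde z_2]$, where $\tilde z_1,\tilde z_2$ are lifts to $A_{\Z/p^2}$. Up to sign it is the standard symplectic bracket \cite{BK}. So $Y=\spec Z$ is a symplectic affine space over $\kk$.

Let $\Gamma\subset\Aut(A)$ be finite. Put $B=A^\Gamma$ and $\tr=\sum_{g\in\Gamma}g$. Since $A$ is simple and has no nontrivial inner automorphisms, the skew group ring $A\rtimes\Gamma$ is simple \cite[Theorem 2.3]{M}. The ideal generated by $\sum_g g$ therefore contains $1$. This gives finitely many $\alpha_j,\beta_j\in A$ with
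\begin{equation}\label{galois}
\sum_j\alpha_j\,g(\beta_j)=\delta_{g,1}\quad(g\in\Gamma),\qquad\text{hence}\qquad z=\sum_j\alpha_j\tr(\beta_jz)\quad(z\in A).
\end{equation}
In particular, $A$ is a finitely generated right $B$-module. The ring $B$ is right Noetherian, because averaging gives $IA\cap B=I$ for every right ideal $I\subset B$.

From now on $S\subset\C$ denotes a finitely generated subring that is smooth over $\Z$. By generic smoothness, every finitely generated subring of $\C$ lies in such a ring. For each of the groups under discussion, we take $S$ so large that $30|\Gamma|$ is invertible in $S$, $\Gamma$ preserves $A_S$, and $\alpha_j,\beta_j\in A_S$. By a \emph{base change} we mean a homomorphism $S\to\F_p\subset\kk$. By the Chebotarev density theorem, every finitely generated subring of $\C$ maps to $\F_p$ for infinitely many $p$ \cite[Lemma 2.1]{T3}. Since $S$ is smooth, a base change lifts to $\Z/p^2$. We put $B_S=A_S^\Gamma$ and $B_\kk=A_\kk^\Gamma$. Averaging shows that $B_\kk=B_S\otimes_S\kk$. For a second group $\Gamma'$ we write $B',B'_S,B'_\kk$.

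\begin{lemma}\label{transfer}
If a finite system of polynomial equations over $S$ has a solution in $\kk$ after every base change, then it has a solution in $\C$.
\end{lemma}

\begin{proof}
Otherwise, by the Nullstellensatz, the ideal generated by the equations over $S$ contains some $0\neq s\in S$. A homomorphism $S[s^{-1}]\to\F_p$ then gives a base change with no solution.
\end{proof}

\begin{lemma}\label{spread}
There is a finite subset of $B$ that generates the $S$-algebra $B_S$ for all large $S$. An isomorphism $B\to B'$ restricts to an isomorphism $B_S\to B'_S$ for all large $S$. If $B$ and $B'$ are Morita equivalent, then for large $S$ the algebras $B_\kk$ and $B'_\kk$ have isomorphic centers after every base change.
\end{lemma}

\begin{proof}
Let $B_0\subset B_S$ be the $S$-subalgebra generated by the elements $\tr(\alpha_j)$, $\tr(\beta_j)$ and $\tr(\beta_jz\alpha_l)$, where $z$ runs over the generators of $A$. By \eqref{galois}, $\sum_j\alpha_jB_0$ is a left ideal of $A_S$ containing $1$. Applying $\tr$ gives $B_S=\tr(A_S)=B_0$. For the second assertion, enlarge $S$ until the isomorphism and its inverse send these generators into $A_S$.

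A Morita equivalence gives an isomorphism $B'\cong eM_r(B)e$, where $e$ is an idempotent and $1=\sum_j s_jet_j$ in $M_r(B)$. For large $S$ the elements $e,s_j,t_j$ lie in $M_r(B_S)$. Then $eM_r(B_S)e$ is generated by the elements $es_je$, $et_je$ and $et_jzs_le$, where $z$ runs over a fixed finite generating set of $M_r(B_S)$. As before, $B'_S\cong eM_r(B_S)e$ once $S$ is large. After a base change $e$ is still a full idempotent, so $B_\kk$ and $B'_\kk$ are Morita equivalent and have isomorphic centers.
\end{proof}

The next lemma is the covering argument of \cite{T1,T2,T3}, in the form that we need.

\begin{lemma}\label{cover}
After any base change, the following hold.
\begin{enumerate}
\item $\Gamma$ acts faithfully on $Z$, and the center of $B_\kk$ is $Z^\Gamma$.
\item Every isomorphism $Z^\Gamma\to Z^{\Gamma'}$ extends to an automorphism of $Z$ that conjugates $\Gamma$ to $\Gamma'$.
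\item Every isomorphism $B_\kk\to B'_\kk$ extends to an automorphism of $A_\kk$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $g\in\Gamma$ acts trivially on $Z$. Since $A_\kk$ is Azumaya and $\operatorname{Pic}(Z)=0$, the Skolem--Noether theorem shows that $g$ is inner on $A_\kk$. Units are scalars, so $g$ acts trivially on $A_\kk$. Then $g=1$ by \eqref{galois}.

The action of $\Gamma$ lifts to $A_{\Z/p^2}$, so it preserves the symplectic form on $Y$. As $|\Gamma|$ is prime to $p$, the fixed locus of each $g\neq1$ is a smooth proper symplectic subvariety, possibly empty. It therefore has codimension at least $2$. Hence $\Gamma$ acts freely on an open set $U\subset Y$ whose complement has codimension at least $2$.

Let $\pi:Y\to Y/\Gamma$ be the quotient map. Let $\mathcal A$ and $\mathcal B$ be the sheaves of algebras on $Y$ and $Y/\Gamma$ defined by $A_\kk$ and $B_\kk$. The map $U\to U/\Gamma$ is an \'etale $\Gamma$-torsor, so Galois descent gives $\mathcal A|_U=\pi^*\mathcal B|_U$. A central element of $B_\kk$ is thus central in $\mathcal A|_U$, and so lies in $Z^\Gamma$. This proves (1). Since $A_\kk$ is free over $Z$, we also obtain
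\begin{equation}\label{sections}
Z=H^0(U_0,\mathcal O),\qquad A_\kk=H^0(U_0,\pi^*\mathcal B)
\end{equation}
for every open $U_0\subset U$ whose complement in $Y$ has codimension at least $2$.

For (2), identify $Y/\Gamma$ with $Y/\Gamma'$ by the given isomorphism. Let $V$ be the intersection of the images of the two free loci, and let $U_0,U_0'\subset Y$ be its preimages under the two quotient maps. Their complements have codimension at least $2$. By purity of the branch locus, the \'etale $\Gamma'$-torsor $U_0\times_VU_0'\to U_0$ extends to $Y$. It is trivial, because the prime-to-$p$ fundamental group of an affine space is trivial \cite[Expos\'es X and XIII]{SGA}. A section gives a morphism $U_0\to U_0'$ of connected \'etale coverings of $V$. By symmetry the two coverings have the same degree, so this morphism is an isomorphism. It matches their groups of deck transformations, which are $\Gamma$ and $\Gamma'$. Now (2) follows from the first equality in \eqref{sections}.

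For (3), apply this construction to the induced isomorphism of centers. The sheaves $\mathcal B$ and $\mathcal B'$ are then identified, and hence so are their pullbacks to $U_0\cong U_0'$. The second equality in \eqref{sections} gives the required extension.
\end{proof}

We now construct the groups $\Gamma_c$. Put $R=\C[a,b,w_1,\dots,w_{n-3}]$ and $E=Rx\oplus Ry\subset A$. The commutator is an $R$-bilinear form on $E$ with values in $R$, and $[y,x]=1$. Let $\mathcal G$ be the group of $\C$-linear automorphisms $g$ of $R\oplus E$ that preserve both summands and the unit, and satisfy
$$g(rr')=g(r)g(r'),\qquad g(re)=g(r)g(e),\qquad g[e,e']=[ge,ge']$$
for $r,r'\in R$ and $e,e'\in E$. Put $h=xy+\frac12$ and
$$\mathfrak q=Rx^2\oplus Rh\oplus Ry^2,\qquad \mathfrak L=\mathfrak q\oplus\bigoplus_tR\partial_t,$$
where $t$ runs over the variables of $R$. Then $\mathfrak L$ is a Lie subalgebra of $A$ and $\mathfrak q$ is an ideal of $\mathfrak L$. The space $\mathfrak q$ is spanned by the elements $ee'+e'e$ with $e,e'\in E$.

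\begin{lemma}\label{extend}
Each $g\in\mathcal G$ extends uniquely to an automorphism of $A$ preserving $\mathfrak L$. This defines an embedding $\mathcal G\subset\Aut(A)$.
\end{lemma}

\begin{proof}
Let $\mathfrak D$ be the Lie algebra of $\C$-linear maps of $R\oplus E$ that preserve both summands and are derivations of the three operations above. Taking commutators defines a map $\mathfrak L\to\mathfrak D$, which we claim is bijective. Subtracting a unique element of $\bigoplus R\partial_t$ from $d\in\mathfrak D$ leaves a traceless $R$-linear endomorphism of $E$. The relations $[x^2,y]=-2x$, $[y^2,x]=2y$, $[h,x]=x$, $[h,y]=-y$ show that $\mathfrak q$ maps bijectively onto these endomorphisms.

Let $g\in\mathcal G$. Conjugation by $g$ preserves $\mathfrak D$. Define $\hat g$ to be $g$ on the variables of $R$ and on $x,y$, and let $\hat g(\partial_t)$ be the element of $\mathfrak L$ that acts as $g\circ\operatorname{ad}(\partial_t)\circ g^{-1}$. The commutator of two elements $\hat g(\partial_t)$ lies in $\mathfrak L$ and acts by zero, so it vanishes. The other Weyl relations are immediate. Thus $\hat g$ is an endomorphism of $A$ extending $g$. It preserves $\mathfrak q$, since this space is spanned by anticommutators of elements of $E$. It also maps $R\partial_t$ into $\mathfrak L$.

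An endomorphism of $A$ that extends $g$ and preserves $\mathfrak L$ must act on $\mathfrak L\cong\mathfrak D$ as conjugation by $g$. So it is unique. It follows that $g\mapsto\hat g$ is multiplicative, and in particular each $\hat g$ is invertible.
\end{proof}

The identity $(1-uv)(1+uv+u^2v^2)+u^3v^3=1$ shows that the matrix of $\tau$ in \eqref{action} has determinant $1$. So $\rho,\tau\in\mathcal G$. The same identity shows that $\epsilon=\tau^2$ fixes $R$ and acts by $-1$ on $E$. Using $\zeta^3=\zeta^{-2}$ one checks on $a,b,x,y$ that $\rho\tau=\tau\rho^{-1}$. Since $\rho$ has order $5$ and $\tau$ has order $4$, the group $\Gamma_c=\langle\rho,\tau\rangle$ has order $20$. Its only involution is $\epsilon$, and its only subgroup of order $5$ is $\langle\rho\rangle$.

For $g\in\Gamma_c$ we have
\begin{equation}\label{partial}
g(\partial_t)=\partial'+Q,\qquad Q\in\mathfrak q,
\end{equation}
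where $\partial'$ is the constant vector field $g\partial_tg^{-1}$ on $R$. If $g$ has a constant matrix in the basis $x,y$, then $Q=0$. This applies to $\rho$, to $\epsilon$, and to all of $\Gamma_0$.

Next we compute the action on the center. Assume that $S$ contains $i$, $\zeta$ and the coefficients of $c$, and fix a base change. We keep the same letters for their images, and we now use $R,\mathfrak q,\mathfrak L$ for the corresponding objects over $\kk$. Write $\sa,\sbb,\sw_j,\sx,\sy,\sd_t$ for the $p$-th powers of $a,b,w_j,x,y,\partial_t$. These are the coordinates on $Y$.

\begin{lemma}\label{center}
The elements $\rho$ and $\tau$ act on $\sa,\sbb,\sw_j,\sx,\sy$ by the formulas \eqref{action}, with every variable replaced by its $p$-th power. The element $\rho$ multiplies $\sd_a$ by $\zeta^{-1}$ and $\sd_b$ by $\zeta$. Modulo $(\sx,\sy)^2$, the element $\tau$ interchanges $\sd_a$ and $\sd_b$, and both $\rho$ and $\tau$ fix the $\sd_{w_j}$. The group $\Gamma_0$ acts linearly on $Y$.
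\end{lemma}

\begin{proof}
We use Jacobson's formula: $(\ell+\ell')^p-\ell^p-\ell'^p$ is a linear combination of iterated commutators of length $p$ in $\ell$ and $\ell'$. For $r,r'\in R$, the element $[rx,r'y]$ commutes with $rx$ and $r'y$. Hence $(rx+r'y)^p=r^p\sx+r'^p\sy$. All coefficients in \eqref{action} lie in $\F_p$, so the first assertion follows.

Write $Q=r_1x^2+r_2h+r_3y^2$ in \eqref{partial}. We have $\sx\sy=\prod_{j\in\F_p}(xy-j)=h^p-h$. Since $\mathfrak q$ is an ideal of $\mathfrak L$, Jacobson's formula shows that
$$g(\sd_t)-\partial'^p-\big(r_1^p\sx^2+r_2^p\sx\sy+r_3^p\sy^2\big)$$
lies in $\mathfrak q$. This element is central, and $\mathfrak q$ acts faithfully on $E$. So it is zero, which gives the remaining assertions.
\end{proof}

The following lemma recovers $c$ from the action on $Y$. Its proof compares the eigenvectors of $\tau$ along its fixed locus with those of $\rho$ near its fixed locus. This is in the spirit of the gluing invariants of equivariant bundles in \cite{KS}. Let $P$ be the polynomial ring over $\kk$ in the variables $\sw_j,\sd_{w_j}$. If $n=3$, then $P=\kk$.

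\begin{lemma}\label{invariant}
Suppose that an automorphism $f$ of $Z$ conjugates $\Gamma_c$ to $\Gamma_{c'}$. Then some automorphism of $P$ carries the ideal $(c(\sw))$ to the ideal $(c'(\sw))$.
\end{lemma}

\begin{proof}
After composing $f$ with an element of $\Gamma_{c'}$, we may assume that it matches the Sylow $2$-subgroups $\langle\tau\rangle$ of the two groups. So it suffices to construct the pair $(P,(c(\sw)))$ intrinsically from $Z$, $\Gamma_c$ and $\langle\tau\rangle$. We use Lemma \ref{center} throughout.

The ideal of the fixed scheme of the unique involution $\epsilon$ is $I=(\sx,\sy)$. Put $C=Z/I$ and $N=I/I^2$. Then $N$ is a free $C$-module with basis $\sx,\sy$, and $\Gamma_c$ acts compatibly on $C$ and $N$. In $C$, the fixed schemes of $\langle\rho\rangle$ and of $\langle\tau\rangle$ have the ideals
$$J=(\sa,\sbb,\sd_a,\sd_b),\qquad K=(\sa-\sbb,\ \sd_a-\sd_b).$$
We have $K\subset J$ and $C/J=P$.

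We claim that the decomposition
\begin{equation}\label{split}
N/J^2N=(C/J^2)\,\sx\oplus(C/J^2)\,\sy
\end{equation}
is intrinsic, up to the order of the summands. The eigenvalues of $\rho$ on $C/J^2$ are $1,\zeta,\zeta^{-1}$. So its eigenvalues on the first summand are $\zeta^{-1},1,\zeta^{-2}$, and those on the second are $\zeta,\zeta^2,1$. Exactly two characters of $\langle\rho\rangle$ occur in $N/JN$, namely $\rho\mapsto\zeta^{-1}$ and $\rho\mapsto\zeta$. Their isotypic components in $N/J^2N$ generate the first and the second summand, respectively. This proves the claim.

Now put $\bar C=C/K=P[\sa,\sd_a]$, $\bar J=J/K=(\sa,\sd_a)$ and $\bar N=N/KN$. The element $\tau$ acts $\bar C$-linearly on $\bar N$. With $s=c(\sw)\sa$, it is given by
$$\tau(\sx)=i\big(-s^3\sx+(1+s^2+s^4)\sy\big),\qquad\tau(\sy)=i\big((1-s^2)\sx+s^3\sy\big).$$
Set
$$\xi_+=(1-s)\sx+(1-s+s^2)\sy,\qquad\xi_-=(1+s)\sx-(1+s+s^2)\sy.$$
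Using $1+s^2+s^4=(1+s+s^2)(1-s+s^2)$, one finds
$$\tau\xi_\pm=\pm i\,\xi_\pm,\qquad\xi_+\wedge\xi_-=-2\,\sx\wedge\sy.$$
So $\xi_+$ and $\xi_-$ are free generators of the two isotypic submodules of $\bar N$ under $\langle\tau\rangle$. The units of $\bar C$ are constants. Hence a generator of either submodule is unique up to $\kk^*$, and so is the generator $\sx\wedge\sy$ of $\Lambda^2\bar N$.

Choose a generator $\xi$ of one of these two submodules. Modulo $\bar J^2$, write $\xi=\xi'+\xi''$ according to \eqref{split}, and define $q\in\bar C/\bar J^2$ by
$$\xi'\wedge\xi''=q\;\sx\wedge\sy.$$
Once the submodule is chosen, $q$ is intrinsic up to $\kk^*$. For $\xi=\xi_\pm$ we obtain
$$q=\pm(1\mp s)(1\mp s+s^2)\equiv\pm1-2c(\sw)\sa\pmod{\bar J^2}.$$
In both cases $q$ is congruent modulo $\bar J$ to a constant $q_0\in\kk^*$. The element $q-q_0$ lies in $\bar J/\bar J^2$, which is a free $P$-module with basis $\sa,\sd_a$. Its images under all $P$-linear maps $\bar J/\bar J^2\to P$ form the ideal $(c(\sw))$, whichever choices were made. This is the required intrinsic description.
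\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Conjugate groups have isomorphic fixed rings, so it suffices to prove the second assertion. Suppose that $A^{\Gamma_c}$ is Morita equivalent to $A^\Gamma$, where $\Gamma\subset Sp_{2n}(\C)$ is finite. Take $S$ large, with a nonzero coefficient of $c$ invertible in $S$, and fix a base change. By Lemmas \ref{spread} and \ref{cover}, some automorphism of $Z$ conjugates $\Gamma_c$ to $\Gamma$.

By Jacobson's formula, the $p$-th power map is additive on the span of the generators of $A_\kk$. Hence $\Gamma$ acts linearly on $Y$. A linear action is isomorphic, by a translation, to its tangent representation at any fixed point. It follows that the action of $\Gamma_c$ on $Y$ is isomorphic to its tangent representation at the origin, which is a fixed point. By Lemma \ref{center}, this representation is the action of $\Gamma_0$ on $Y$. Lemma \ref{invariant} now gives $c(\sw)=0$ in $P$, contrary to the choice of $S$.
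\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
Assume (3). Let $g\in\mathcal G$ send $a,b,w_1$ to $\lambda a,\lambda b,\mu w_1+\nu$, and fix $x$, $y$ and the other $w_j$. Then $g(ca)=c'a$ and $g(cb)=c'b$, so $g\Gamma_cg^{-1}=\Gamma_{c'}$. Thus (3) implies (1). Clearly (1) implies (2).

Assume (2), take $S$ large, and fix any base change. Lemmas \ref{spread}, \ref{cover} and \ref{invariant} give an automorphism $f$ of $P$ and $\lambda\in\kk^*$ such that
$$c'(\sw_1)=\lambda f(c(\sw_1)).$$
If $c$ is constant over $\kk$, then $c'=\lambda c$ over $\kk$. Otherwise, let $r\in\kk$ be a root of $c$. Then $f(\sw_1-r)$ is an irreducible factor of the nonzero polynomial $c'(\sw_1)$, so it is a linear polynomial in $\sw_1$. Hence $f(\sw_1)=\mu\sw_1+\nu$ with $\mu\neq0$.

In either case, the system
$$c'(w_1)=\lambda c(\mu w_1+\nu),\qquad\lambda\mu\kappa=1$$
in the unknowns $\lambda,\mu,\nu,\kappa$ has a solution in $\kk$. By Lemma \ref{transfer} it has a solution in $\C$, which is (3).
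\end{proof}

For the last theorem we must return to characteristic $0$ with an automorphism. This requires a bound on its degree that does not depend on $p$.

\begin{proof}[Proof of Theorem \ref{iso}]
Let $\phi:B\to B'$ be an isomorphism, and let $z$ be one of the $2n$ generators of $A$. Since $A$ is a Noetherian right $B$-module, the chain of submodules $\sum_{j\leq m}z^jB$ stabilizes. So there is a relation
$$z^d=\sum_{j<d}z^jb_j,\qquad b_j\in B.$$
Choose such a relation for each generator, and similarly over $B'$, with coefficients $b'_j$. Let $D$ bound the degrees of all the elements $\phi(b_j)$ and $\phi^{-1}(b'_j)$. Take $S$ so large that these relations are defined over $S$ and $\phi(B_S)=B'_S$.

After any base change, Lemma \ref{cover} extends $\phi$ to an automorphism $\psi$ of $A_\kk$. We have
$$\psi(z)^d=\sum_{j<d}\psi(z)^j\phi(b_j).$$
If $\deg\psi(z)>D$, then the left side has larger degree than every term on the right. Hence $\deg\psi(z)\leq D$. Likewise $\deg\psi^{-1}(z)\leq D$.

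Now consider pairs of mutually inverse endomorphisms of the Weyl algebra, both sending the generators to elements of degree at most $D$, such that the first agrees with $\phi$ on the finite generating set of Lemma \ref{spread}. These pairs are the solutions of a finite system of polynomial equations over $S$. We have shown that the system has a solution after every base change. By Lemma \ref{transfer}, $\phi$ extends to an automorphism $\psi$ of $A$.

It remains to show that an automorphism $\sigma$ of $A$ fixing $B$ pointwise belongs to $\Gamma$. By \eqref{galois},
$$\sigma(z)=\sum_{g\in\Gamma}\gamma_g\,g(z),\qquad\text{where }\gamma_g=\sum_j\sigma(\alpha_j)g(\beta_j).$$
The simple ring $A\rtimes\Gamma$ acts faithfully on $A$. So comparing coefficients in the identity $\sigma(zz')=\sigma(z)\sigma(z')$, viewed as an identity of operators in $z'$, gives $\gamma_g\,g(z)=\sigma(z)\gamma_g$ for all $g$ and $z$. Pick $g$ with $\gamma_g\neq0$. Then $\gamma_gA=A\gamma_g$ is a nonzero ideal, so $\gamma_g$ is a unit and hence a scalar. Therefore $\sigma=g$.

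Thus $\Gamma$ is the full pointwise stabilizer of $B$, and likewise $\Gamma'$ is that of $B'$. It follows that $\psi\Gamma\psi^{-1}=\Gamma'$. Taking $\Gamma'=\Gamma$, we see that the restriction map $N(\Gamma)\to\Aut(B)$ is surjective with kernel $\Gamma$.
\end{proof}

\begin{remark}
Our construction uses the three variables $a,b,x$, and it says nothing about $A_2$. This is the only rank in which the linearization problem is left open. By Theorem \ref{iso}, that case is equivalent to asking whether every fixed ring of $A_2$ under a finite group is isomorphic to the fixed ring of a linear one. We also do not know whether a finite abelian group can act non-linearizably on some $A_n$.
\end{remark}

\begin{thebibliography}{MMP}

\bibitem[A]{A} J. Alev, \emph{Actions de groupes sur $A_1(\C)$}, in: Ring theory (Antwerp, 1985), Lecture Notes in Math. 1197, Springer, 1986, 1--9.

\bibitem[AHV]{AHV} J. Alev, T. Hodges, J.-D. Velez, \emph{Fixed rings of the Weyl algebra $A_1(\C)$}, J. Algebra 130 (1990), 83--96.

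\bibitem[AP]{AP} J. Alev, P. Polo, \emph{A rigidity theorem for finite group actions on enveloping algebras of semisimple Lie algebras}, Adv. Math. 111 (1995), 208--226.

\bibitem[BH]{BH} H. Bass, W. Haboush, \emph{Some equivariant K-theory of affine algebraic group actions}, Comm. Algebra 15 (1987), 181--217.

\bibitem[BK]{BK} A. Belov-Kanel, M. Kontsevich, \emph{Automorphisms of the Weyl algebra}, Lett. Math. Phys. 74 (2005), 181--199.

\bibitem[FM]{FM} G. Freudenburg, L. Moser-Jauslin, \emph{A nonlinearizable action of $S_3$ on $\C^4$}, Ann. Inst. Fourier 52 (2002), 133--143.

\bibitem[KS]{KS} H. Kraft, G. Schwarz, \emph{Reductive group actions with one-dimensional quotient}, Publ. Math. IH\'ES 76 (1992), 1--97.

\bibitem[MMP]{MMP} M. Masuda, L. Moser-Jauslin, T. Petrie, \emph{Equivariant algebraic vector bundles over representations of reductive groups: applications}, Proc. Nat. Acad. Sci. USA 88 (1991), 9065--9066.

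\bibitem[M]{M} S. Montgomery, \emph{Fixed rings of finite automorphism groups of associative rings}, Lecture Notes in Math. 818, Springer, 1980.

\bibitem[R]{R} P. Revoy, \emph{Alg\`ebres de Weyl en caract\'eristique $p$}, C. R. Acad. Sci. Paris S\'er. A 276 (1973), 225--228.

\bibitem[S]{S} G. Schwarz, \emph{Exotic algebraic group actions}, C. R. Acad. Sci. Paris S\'er. I 309 (1989), 89--94.

\bibitem[SGA]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[T1]{T1} A. Tikaradze, \emph{The Weyl algebra as a fixed ring}, Adv. Math. 345 (2019), 756--766.

\bibitem[T2]{T2} A. Tikaradze, \emph{Derived invariants of the fixed ring of enveloping algebras of semisimple Lie algebras}, arXiv:1908.06551.

\bibitem[T3]{T3} A. Tikaradze, \emph{The inverse Galois problem for Cherednik algebras}, arXiv preprint, December 2020.

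\end{thebibliography}

\end{document}
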